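\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\pr}{pr}

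\begin{document}

\title[Points on Atkin-Lehner quotients of almost all levels]{Rational and low-degree points on Atkin-Lehner quotients of modular curves of almost all levels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Elkies' boundedness conjecture for the curves $X_0(N)^*$ holds on a set of levels of density one, uniformly over all number fields of small degree. The number of $N\le X$ for which $X_0(N)^*$ has a point of degree at most $d$ that is neither a cusp nor a CM point is $O(X\log(2d)/\log X)$. Among levels with sufficiently many prime factors it is $O_{d,\eps}(X^\eps)$. For almost all square-free $N$, the cusp is the only rational point. The proof combines a Vojta-type inequality twisted by Hecke operators with the theorem of Gross--Zagier and Kolyvagin--Logach\"ev and with isogeny estimates.
\end{abstract}

\maketitle

\section{Introduction}

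For $N\ge1$, write $\omega(N)$ for the number of primes dividing $N$. The modular curve $X_0(N)$ carries an action of the Atkin-Lehner group $W(N)\cong(\Z/2\Z)^{\omega(N)}$, with quotient $X_0(N)^*$. We call an algebraic point $P$ of a modular curve \emph{exceptional} if it is neither a cusp nor a CM point. Its \emph{degree} is $[\Q(P):\Q]$.

Elkies~\cite{Elk} showed that every non-CM $\Q$-curve is isogenous to one arising from an exceptional rational point of some $X_0(N)^*$ with $N$ square-free. He conjectured that exceptional rational points exist for only finitely many $N$. They are common at small levels, as the following result of Ad\v{z}aga, Chidambaram, Keller and Padurariu shows. It completed a series of Chabauty computations by several authors.

\begin{theorem}[{\cite[Main Theorem]{ACKP}}]\label{thm:ACKP}
For each of the $64$ levels for which $X_0(N)^*$ is hyperelliptic, the known points of small height are all of the rational points. Of the $39$ square-free levels among them, exactly $32$ have an exceptional rational point.
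\end{theorem}

Since then, Ad\v{z}aga, Derickx and Keller~\cite{ADK} have simplified quadratic Chabauty for square-free levels and settled $N=187,247,319$. Assaf, Hashimoto and Shnidman~\cite{AHS} found further exceptional points in genus $3$ and $4$. For non-squarefree $N$, Hashimoto, Keller and Le Fourn~\cite{HKL} bounded the denominators of the $j$-invariants and treated the curves of genus at most $5$. Large proper prime powers had been settled by Bilu, Parent and Rebolledo~\cite{BPR}. The last two works use quotients of the Jacobian of rank $0$, which are not expected to exist when $N$ is square-free.

As far as we know, the levels at which $X_0(N)^*(\Q)$ is determined in the literature form a set of density zero. We treat a set of density one, and we allow points of higher degree. Let $\cE_d$ be the set of all $N$ for which $X_0(N)^*$ has an exceptional point of degree at most $d$.

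\begin{maintheorem}
Let $d\ge1$ be an integer and let $X\ge3$.
\begin{enumerate}
\item[(a)] With an absolute implied constant,
\[
\#\{N\in\cE_d: N\le X\}\ll \frac{X\log(2d)}{\log X}.
\]
\item[(b)] For every $\eps>0$ there is $r_0=r_0(d,\eps)$ such that
\[
\#\{N\in\cE_d: N\le X,\ \omega(N)\ge r_0\}\ll_{d,\eps}X^{\eps}.
\]
\item[(c)] The number of square-free $N\le X$ for which $X_0(N)^*$ has a point of degree at most $d$ other than its cusp $\infty$ is $\asymp_d X/\sqrt{\log X}$. In particular, $X_0(N)^*(\Q)=\{\infty\}$ for almost all square-free $N$.
\end{enumerate}
\end{maintheorem}

\begin{remark}
The bound in (a) is $o(X)$ as long as $d=X^{o(1)}$. Parts (a) and (b) pass at once to the coverings $X_0(N)/W'$, for arbitrary subgroups $W'\subseteq W(N)$.
\end{remark}

\begin{remark}
We do not prove Elkies' conjecture itself, which says that $\cE_1$ is finite. Our argument needs a divisor $M$ of $N$ of intermediate size, so it says nothing about prime levels. This is why (a) stops at $X/\log X$. Moreover, for each $M$ it leaves one isogeny class that we cannot exclude.
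\end{remark}

\begin{remark}
Assuming the Bombieri--Lang conjecture, Turcas~\cite[\S1.5]{Tur} bounds cyclic isogenies of non-CM elliptic curves in terms of the degree of the field. This concerns levels with $\omega(N)$ bounded, so it complements (b): together they give $\#\{N\in\cE_d:N\le X\}\ll_{d,\eps}X^\eps$ under that conjecture. Turcas~\cite[\S1.4]{Tur} also reports an announcement by Alp\"oge, with proofs omitted, of the conjecture and of a bound $O(d^4)$ for prime isogeny degrees. Such a bound would sharpen (a). It would not apply to levels whose prime factors are all below $16^{\omega(N)}$, which (b) covers. Our results are unconditional and use none of this.
\end{remark}

A point of degree $d$ on $X_0(N)^*$ gives points of degree at most $2^{\omega(N)}d$ on $X_0(M)$ for each $M\mid N$. In a fixed degree, these are finite in number for large $M$ by Frey~\cite{Fre}. This does not suffice, since $\omega(N)\to\infty$ on a set of density one. Instead we compute approximately the N\'eron--Tate pairing of any two points of height at least $M^{60}$, one newform at a time. Points in unrelated isogeny classes turn out to give independent rational points on the Jacobian, and a factor of rank one over its Hecke algebra has no room for two of them.

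The height inequality follows Vojta's method~\cite{Voj}. The use of the arithmetic Siu inequality in that method is due to Yuan~\cite{Yu2}. Playing independence against the rank goes back to Dem'janenko and Manin. Rank one quotients were used for quadratic Chabauty by Dogra and Le Fourn~\cite{DLF}, and height bounds polynomial in the level appear in work of Parent~\cite{Par}. We use isogeny estimates as in~\cite{BPR}, and isogeny trees as in~\cite{Elk}.

Section~\ref{sec:methods} collects the tools and ends with the estimate for the height pairing. Section~\ref{sec:divisor} applies it to levels with a common divisor. Section~\ref{sec:count} deduces the Main Theorem.

\section{Methods used}\label{sec:methods}

Implied constants are absolute unless indicated otherwise. Throughout this section, $M$ is an odd square-free integer larger than a suitable absolute constant. Put $Y=X_0(M)$ and $Y^*=X_0(M)^*$. Let $J$ be the Jacobian of $Y$ and $g$ its genus. Write $\psi(m)=m\prod_{\ell\mid m}(1+1/\ell)$ and $\psi=\psi(M)$. Then $j$ has degree $\psi$ on $Y$, and
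\[
M\le\psi\le M^2,\qquad g-1\le\psi/12.
\]
For a non-cuspidal point $x$, let $H(x)=h(j(x))$, where $h$ is the absolute logarithmic Weil height.

Let $[x]$ be the class of $x-\infty$ in $J(\Qb)\otimes\R$. We normalize the N\'eron--Tate pairing $\langle\ ,\ \rangle$ to be minus the arithmetic intersection pairing of flat divisors. All heights and intersection numbers are divided by the degree of the base field.

Let $\cF$ be the set of newforms of weight $2$ and level $M$ fixed by $W(M)$. For $f\in\cF$, let $x_f$ be the $f$-isotypic component of $[x]$. Differences of cusps are torsion by Manin--Drinfeld, so $x_f$ depends only on the image of $x$ in $Y^*$. Let $\T\subseteq\End(J)\otimes\Q$ be the factor of the Hecke algebra belonging to $\cF$. It is dense in $\R^{\cF}$ via $t\mapsto(t_f)$. We put $\|t\|^2=\sum t_f^2$ and note that
\[
\langle t[x],[y]\rangle=\sum_{f\in\cF}t_f\langle x_f,y_f\rangle .
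\]

We use three known estimates.
\begin{enumerate}
\item[(E1)] If $E\to E'$ is an isogeny of degree $m$, then $|h(j_E)-h(j_{E'})|\ll\log 2m$ (Pazuki~\cite{Paz}).
\item[(E2)] The modular polynomial $\Phi_m$ has logarithmic height $O(\psi(m)\log 2m)$ (Cohen~\cite{Coh}).
\item[(E3)] Geometrically isogenous elliptic curves $E,E'$ over a field of degree $D$ are linked by an isogeny of degree $O\big(D^2(h(j_E)+\log 2D)^2\big)$ (Gaudron--R\'emond~\cite[Th\'eor\`eme~1.4]{GR}).
\end{enumerate}

\subsection{Newforms of rank one}

Every $f\in\cF$ has root number $-1$. Let $\cF_1$ be the set of $f\in\cF$ with $L'(f,1)\ne0$.

\begin{theorem}[Gross--Zagier~\cite{GZ}, Kolyvagin--Logach\"ev~\cite{KL}]\label{thm:GZK}
For $f\in\cF_1$, the $f$-isotypic part of $J(\Q)\otimes\R$ has dimension one.
\end{theorem}

The next lemma is a standard first moment computation. See~\cite{Duk,KM} for the method and for much stronger results at prime level.

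\begin{lemma}\label{lem:rankone}
We have $\#\cF_1\ge M^{1/2}$.
\end{lemma}

\begin{proof}
For $q\mid M$ and $n$ prime to $M$, the trace formula for $T_nw_q$ \cite{Yam,SZ} gives
\[
\Tr\big(T_nw_q\mid S_2^{\mathrm{new}}(M)\big)=\delta\dim S_2^{\mathrm{new}}(M)+O_\eps\big((n+\sqrt{nM})(nM)^\eps\big).
\]
Here $\delta=1$ if $q=1$ and $n$ is a square, and $\delta=0$ otherwise. Indeed, on the full cuspidal space the elliptic terms are indexed by the multiples $s$ of $q$ with $s^2<4nq$, and each is $O_\eps(\sqrt{nq}\,(nM)^\eps)$. The other terms, apart from the identity term, are $O_\eps(n(nM)^\eps)$. M\"obius inversion over the levels between $q$ and $M$ then isolates the new part.

Averaging over $q$, we find that $\sum_{f\in\cF}a_f(n)$ equals $D$ for square $n$ and $0$ otherwise, up to the same error. Here $D=2^{-\omega(M)}\dim S_2^{\mathrm{new}}(M)\gg_\eps M^{1-\eps}$. For $\ell\mid M$ we have $a_f(\ell)=-1$. With $Q=\sqrt M/2\pi$, the functional equation gives
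\[
L'(f,1)=2\sum_{n\ge1}\frac{a_f(n)}{n}\int_{n/Q}^\infty e^{-u}\frac{du}{u}.
\]
Summing over $f$ and applying Mellin inversion to the main term,
\[
\sum_{f\in\cF}L'(f,1)=\frac{D}{\pi i}\int_{(1)}\zeta(2+2s)\prod_{\ell\mid M}(1-\ell^{-1-s})\,Q^s\,\Gamma(1+s)\frac{ds}{s^2}+O_\eps(M^{3/4+\eps}).
\]
Move the contour to $\operatorname{Re}s=-1/4$, where the integral is $O(M^{-1/9})$. The residue at $0$ is
\[
\zeta(2)\frac{\varphi(M)}{M}\Big(\log Q+\sum_{\ell\mid M}\frac{\log\ell}{\ell-1}+O(1)\Big).
\]
Hence the sum is $\gg_\eps M^{1-\eps}$. The series for $L'(f,1)$ and the bound $|a_f(n)|\le\sigma_0(n)\sqrt n$ give $L'(f,1)\ll_\eps M^{1/4+\eps}$. The lemma follows.
\end{proof}

\subsection{Isogeny trees}\label{ssec:trees}

Let $\cI$ be an isogeny class of non-CM elliptic curves over $\Qb\subset\C$. It is the restricted product of the vertex sets of the $\ell$-isogeny trees $\cT_\ell$. Two curves at distance $n_\ell$ in each $\cT_\ell$ are linked by a cyclic isogeny of degree $\prod\ell^{n_\ell}$, which generates all homomorphisms between them. A point $x$ of $Y^*$ belonging to $\cI$ amounts to an unoriented edge $x_\ell$ of $\cT_\ell$ for each $\ell\mid M$ and a vertex $x_\ell$ for each $\ell\nmid M$.

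Let $x,y\in Y$ be exceptional and $f\in\cF$. If $x$ and $y$ belong to different isogeny classes, put $\rho_f(x,y)=0$. Otherwise they are represented by points $\tau$ and $\alpha\tau$ of the upper half plane. Here $\alpha$ is a primitive integer matrix whose determinant is the degree of the cyclic isogeny between the two curves. In this case put
\[
\rho_f(x,y)=(f|\alpha,f)/(f,f),
\]
where the Petersson product is normalized by the volume. Thus $|\rho_f|\le1$.

This is a matrix coefficient of the automorphic representation generated by $f$, in which $f$ is a pure tensor. So $\rho_f(x,y)=\prod_\ell\rho_{f,\ell}(x_\ell,y_\ell)$. The local factor depends only on the distance $n$ between $x_\ell$ and $y_\ell$, where adjacent edges have distance $1$. It equals $1$ for $n=0$, and for $n\ge1$ it is as follows.

For $\ell\nmid M$, it is the eigenvalue of averaging over a sphere of radius $n$, namely $(a_f(\ell^n)-a_f(\ell^{n-2}))/\psi(\ell^n)$ with $a_f(\ell^{-1})=0$. Hence
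\begin{equation}\label{eq:good}
|\rho_{f,\ell}(n)|\le(n+1)\ell^{-n/2},\qquad |\rho_{f,\ell}(1)|\le\frac{2\sqrt\ell}{\ell+1}.
\end{equation}
For $\ell\mid M$, the vectors attached to the edges through a vertex sum to zero, because $f$ is new. Hence $\rho_{f,\ell}(n-1)+\ell\rho_{f,\ell}(n)=0$, so
\begin{equation}\label{eq:bad}
\rho_{f,\ell}(n)=(-1/\ell)^n .
\end{equation}
In particular, $\rho_f$ is a real symmetric Galois-invariant kernel on the exceptional points of $Y^*$. With $m=\det\alpha$, it satisfies
\begin{equation}\label{eq:decay}
|\rho_f(x,y)|\le M\sigma_0(m)m^{-1/2}\ll Mm^{-1/3}.
\end{equation}

\subsection{Correspondences of small degree}

For a primitive integer matrix $\alpha$ of determinant $m>0$, let $Z_\alpha\subset Y\times Y$ be the curve parametrized by $(\tau,\alpha\tau)$. Let $Y_\alpha$ be its normalization. The two projections $Y_\alpha\to Y$ have the same degree $e_\alpha$.

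The function field of $Y_\alpha$ is generated by $j=j(\tau)$ and the three functions $j(M\tau)$, $j(\alpha\tau)$, $j(M\alpha\tau)$. Each of the three is a root of $\Phi_{m'}(j,\cdot)$ for some $m'\le mM$. For $m\le M^6$ this gives
\begin{equation}\label{eq:degj}
\deg j=e_\alpha\psi\le M^{18}.
\end{equation}

The commutation argument in the next proof is familiar from the study of automorphisms of modular curves; compare~\cite{KeMo}.

\begin{lemma}\label{lem:corr}
Let $\Gamma\subset Y\times Y$ be an irreducible curve over $\Qb$ whose projections have degrees $e_1,e_2$ with $1\le e_i\le\psi/1000$. Then $\Gamma=Z_\alpha$ for some $\alpha$ with $\det\alpha\le M^6$.
\end{lemma}

\begin{proof}
Since $J$ is semistable, its endomorphisms are defined over $\Q$ \cite{Rib}. They commute with Frobenius modulo $2$, and hence with $T_2$ by the Eichler--Shimura relation. So for all $x,x'\in Y$,
\[
\Gamma T_2x+T_2\Gamma x'\sim T_2\Gamma x+\Gamma T_2x'.
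\]
These effective divisors have degree at most $6\psi/1000$. The gonality of $Y$ is at least $7\psi/800$ by~\cite{Abr}, so they are equal. Thus $\Gamma T_2x-T_2\Gamma x$ is independent of $x$. For general $x$ its support avoids any given finite set. Hence $\Gamma T_2=T_2\Gamma$ as correspondences.

As $T_2\infty=3\infty$, the support of $\Gamma\infty$ is a finite $T_2$-stable set. It therefore consists of cusps. The group $W(M)$ commutes with $T_2$ and is transitive on the cusps. So $T_2$ fixes every cusp, and to show that $\Gamma$ is some $Z_\alpha$ we may assume $(\infty,\infty)\in\Gamma$.

By Puiseux expansion, the branches of $\Gamma$ at this point are given by finitely many functions, taken modulo $\Z$,
\[
\phi(\tau)=r\tau+\beta+\eps(\tau),\qquad r\in\Q_{>0},\quad \eps(\tau)\to0\text{ as }\operatorname{Im}\tau\to\infty .
\]
The branches of $T_2\Gamma$ are $2\phi(\tau)$ and $(\phi(\tau)+b)/2$ with $b\in\{0,1\}$. Those of $\Gamma T_2$ are $\phi(2\tau)$ and $\phi((\tau+b)/2)$. Compare the branches of largest slope. As $\phi$ runs over the branches with maximal $r$, the functions $2\phi(\tau)$ are a permutation of the functions $\phi(2\tau)$.

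Iterating gives $\phi(2^s\tau)\equiv2^s\phi(\tau)$ for such a $\phi$ and some $s\ge1$. It follows that $\beta\in\Q$ and $\eps(2^s\tau)=2^s\eps(\tau)$, which forces $\eps=0$. So $\Gamma$ has the form $Z_\alpha$. Finally, $(j,j)$ maps $Z_\alpha$ onto the curve $\Phi_m=0$ with $m=\det\alpha$. Hence $m\le\psi(m)\le e_1\psi\le M^6$.
\end{proof}

Let $F_1,F_2$ be the fibre classes on $Y\times Y$.

\begin{lemma}\label{lem:base}
Let $L$ be a $\Q$-line bundle on $Y\times Y$ with $L\cdot F_i>0$, $(L\cdot F_1)(L\cdot F_2)=100$ and $L^2\ge198$. Then the stable base locus of $L$ lies in the union of the $Z_\alpha$ with $\det\alpha\le M^6$.
\end{lemma}

\begin{proof}
The bundle $L$ is big. Let $\Pi$ be the positive part of its Zariski decomposition. The negative part is supported on curves $\Gamma$ with $\Pi\cdot\Gamma=0$. By Nakamaye's theorem, the stable base locus of $\Pi$ also lies in the union of such curves; see~\cite[Theorems~2.3.19 and~10.3.5]{Laz}. It remains to identify them.

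By the Hodge index theorem, $q(D)=(D\cdot F_1)(D\cdot F_2)-D^2/2$ is a positive semidefinite quadratic form. Put $\pi_i=\Pi\cdot F_i$. We have $0\le\pi_i\le L\cdot F_i$ and $\Pi^2\ge L^2$. So $q(\Pi)\le1$ and $\pi_1\pi_2\ge99$.

Let $\Gamma$ be irreducible with $\Pi\cdot\Gamma=0$. It is not a fibre, so $e_i=\Gamma\cdot F_i\ge1$. By Cauchy--Schwarz,
\[
99e_1e_2\le\tfrac14(\pi_1e_2+\pi_2e_1)^2\le q(\Pi)q(\Gamma)\le q(\Gamma).
\]
Adjunction and Riemann--Hurwitz give
\[
\Gamma^2+(2g-2)(e_1+e_2)\ge(2g-2)\max e_i,
\]
that is, $q(\Gamma)\le e_1e_2+(g-1)\min e_i$. Hence $\max e_i\le(g-1)/98\le\psi/1000$, and Lemma~\ref{lem:corr} applies.
\end{proof}

\subsection{Adelic line bundles and discs}

We use adelic $\Q$-line bundles in the sense of Zhang~\cite{Zha}. We call one \emph{nef} if it is a uniform limit of nef hermitian models. On $Y$ or $Y_\alpha$, let $\bar A$ be the pullback under $j$ of $\cO(1)$ with its Weil metric. It is nef, its height function is $H$, and $\bar A^2=0$.

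Pulling back symmetric bundles on $J$ and $J\times J$ with their canonical metrics, we obtain $\bar\Theta$ on $Y$ and $\bar B_t$ on $Y\times Y$ for $t\in\T$. Their heights are
\[
h_{\bar\Theta}(x)=\langle[x],[x]\rangle,\qquad h_{\bar B_t}(x,y)=\langle t[x],[y]\rangle .
\]
The bundle $\bar\Theta$ is nef of degree $2g$. The bundle $\bar B_t$ comes from the Poincar\'e bundle, so it has degree zero and curvature zero on all fibres of both projections. The Lefschetz formula gives
\begin{equation}\label{eq:lef}
B_t^2=-2\|t\|^2,\qquad B_t\cdot Z_\alpha=2e_\alpha\sum_f t_f\,\frac{(f|\alpha,f)}{(f,f)}.
\end{equation}

For a place $v$ of a number field $K$, put $n_v=[K_v:\Q_v]/[K:\Q]$.

\begin{lemma}\label{lem:disc}
Let $\det\alpha\le M^6$, and let $z\in Y_\alpha(K)$ be exceptional. Then $u=j-j(z)$ is a local parameter at $z$. There are radii $0<r_v\le1$, almost all equal to $1$, with
\[
R(z):=-\sum_vn_v\log r_v\ll M^8(H(z)+1),
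\]
such that the local inverse of $u$ extends to an analytic embedding of the disc $|u|_v<r_v$ into $Y_\alpha$. For archimedean $v$ it extends to $|u|_v<2r_v$. In particular, this holds for $Y=Y_1$.
\end{lemma}

\begin{proof}
Let $j'$ be one of the three further generators of the function field, so that $\Phi_{m'}(j,j')=0$ with $m'\le M^7$. Since $z$ is not CM, $\Phi_{m'}(j(z),\cdot)$ has simple roots. Put $\xi=j'-j'(z)$. After division by a constant, the equation reads
\[
\xi+\sum_{(a,b)\ne(0,0),(0,1)}c_{ab}u^a\xi^b=0.
\]
Let $\beta_v=\max(1,\max|c_{ab}|_v)$. By (E1) and (E2),
\[
\sum_vn_v\log\beta_v\ll\psi(m')(H(z)+\log M)\ll M^8(H(z)+1).
\]

Measure $u$ in units of size $\beta_v^{-2}$ and $\xi$ in units of size $\beta_v^{-1}$. The equation keeps its shape, and now all $|c_{ab}|_v\le1$. For finite $v$, the formal solution $\xi(u)$ therefore converges for $|u|_v<\beta_v^{-2}$. For archimedean $v$, the rescaled solution is majorized by that of the fixed equation $\xi=\sum u^a\xi^b$, with the same range of indices. So it converges for $|u|_v<c\beta_v^{-2}$, with $c>0$ absolute.

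All generators are thus power series in $u$, so $u$ is a local parameter. Take the least of the three radii, halved if $v$ is archimedean. The series map the disc to an affine model of $Y_\alpha$, and this map lifts to the normalization. It is an embedding because it is a section of $u$.
\end{proof}

\begin{lemma}\label{lem:NT}
For exceptional $x\in Y(\Qb)$ we have $h_{\bar\Theta}(x)\ll M^8(H(x)+1)$.
\end{lemma}

\begin{proof}
Let $\bar x$ be the divisor $x$ with the Green functions $g_v$ equal to $\log(r_v/|u|_v)$ on the embedded disc $|u|_v<r_v$ and to $0$ elsewhere. The curvature of $\bar x$ is supported where $g_v=0$, so $\bar x^2=-R(x)$. Also
\[
\bar x\cdot\bar A=H(x)+\sum_vn_v\int g_v\,c_1(\bar A)_v=H(x)+O(1).
\]
Indeed, $c_1(\bar A)_v$ lies over the Gauss point for finite $v$, and is the pullback of Haar measure on $|j|=1$ for archimedean $v$. The divisor $x-A/\psi$ has class $[x]$. The arithmetic Hodge index theorem of Faltings and Hriljac gives
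\[
h_{\bar\Theta}(x)\le-(\bar x-\bar A/\psi)^2=R(x)+2(H(x)+O(1))/\psi.\qedhere
\]
\end{proof}

Let $V/K$ be a projective variety of dimension $n$, and $\bar L$ an adelic line bundle on $V$. The sections of sup norm at most $1$ at all finite places form a lattice. We give it the norm $\|s\|=\max_{v\mid\infty}\|s\|_{v,\sup}$. Let $\chi(\bar L)$ be the logarithm of the ratio of the volume of the unit ball to the covolume.

\begin{theorem}[{Zhang~\cite[Theorem~1.10]{Zha}, Yuan~\cite[Theorem~2.2]{Yu1}}]\label{thm:YZ}
Let $\bar L_1,\bar L_2$ be nef, with $L_1,L_2$ ample.
\begin{enumerate}
\item[(i)] If $h_{\bar L_1}\le\mu$ on a Zariski dense set, then $\bar L_1^{n+1}\le(n+1)\mu L_1^n$.
\item[(ii)] As $\nu\to\infty$ through sufficiently divisible integers,
\[
\limsup\frac{\chi(\nu\bar L_1-\nu\bar L_2)}{[K:\Q]\,\nu^{n+1}}\ge\frac{\bar L_1^{n+1}-(n+1)\bar L_1^n\bar L_2}{(n+1)!}.
\]
\end{enumerate}
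\end{theorem}

Yuan states (ii) for ample hermitian models, with no condition on the sign of the right side. The form above follows because both sides are continuous under uniform limits of metrics.

\subsection{A Vojta-type inequality}

We treat two cases together:
\begin{itemize}
\item $n=2$, $V=Y\times Y$, and $\iota\colon V\to Y\times Y$ is the identity;
\item $n=1$, $V=Y_\alpha$ with $\det\alpha\le M^6$, and $\iota\colon V\to Y\times Y$ is the natural map.
\end{itemize}
Let $z=(z_i)_{i\le n}\in V(\Qb)$ have exceptional coordinates with $H(z_i)\ge M^{60}$. Let $\cH$ be the geometric mean of the $H(z_i)$. Choose positive rationals $\lambda_1,\lambda_2$ with $\lambda_1\lambda_2=1$ and $\lambda_iH(z_i)\le2\cH$ for $i\le n$, taking $\lambda_1=\lambda_2=1$ if $n=1$. Put $\bar A_\lambda=\sum_{i\le n}\lambda_i\pr_i^*\bar A$.

\begin{proposition}\label{prop:vojta}
Let $\bar L=\delta\bar A_\lambda+\iota^*\bar B_t$, where $\delta\in\Q$, $|\delta|\le1$, $t\in\T$ and $\|t\|\le1$. If $z$ is not in the stable base locus of $L$, then $h_{\bar L}(z)\ge-5\cH/\psi$.
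\end{proposition}

\begin{proof}
Work over a number field $K$ over which everything is defined. Put $\bar L'=\bar L+\bar A_\lambda/\psi$ and $\Lambda=\max\lambda_i$, so that
\begin{equation}\label{eq:Lambda}
1\le\Lambda\le2\cH M^{-60}.
\end{equation}
Suppose the claim fails. Since $h_{\bar A_\lambda}(z)\le4\cH$, we then have $h_{\bar L'}(z)<-\cH/\psi$. We estimate $\chi(\nu\bar L')$ from both sides, for large and sufficiently divisible $\nu$.

\emph{Step 1: a lower bound.} Put
\[
\bar L_2=\bar A_\lambda+\iota^*(\lambda_1\pr_1^*\bar\Theta+\lambda_2\pr_2^*\bar\Theta),\qquad \bar L_1=\bar L'+\bar L_2 .
\]
The form $\lambda_1\langle a,a\rangle+\lambda_2\langle b,b\rangle+\langle ta,b\rangle$ is positive definite, as $|t_f|\le1$. So $\bar L_1$ and $\bar L_2$ are nef, with ample underlying bundles. By \eqref{eq:degj} and \eqref{eq:lef} we have $(L_1+L_2)^n\ll M^{18}$, and therefore
\begin{equation}\label{eq:dim}
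\dim H^0(V,\nu L')\ll M^{18}\nu^n.
\end{equation}

Call $z'\in V$ a \emph{test point} if every $2j(z_i')$ is a root of unity. Test points are Zariski dense. They are not CM, since their $j$-invariants are not integral. By (E1), both coordinates of $\iota(z')$ have $H\ll\log M$. By Lemma~\ref{lem:NT}, the heights of $z'$ for $\bar L_1$, $\bar L_2$ and $\bar L'$ are $O(\Lambda M^9)$.

Intersection numbers of nef bundles are non-negative. So Theorem~\ref{thm:YZ}(i) gives $\bar L_1^n\bar L_2\le(\bar L_1+\bar L_2)^{n+1}\ll\Lambda M^{27}$, and part (ii) gives
\begin{equation}\label{eq:lower}
\limsup\frac{\chi(\nu\bar L')}{[K:\Q]\,\nu^{n+1}}\ge-O(\Lambda M^{27}).
\end{equation}
Moreover, let $s\ne0$ be a lattice section of $\nu\bar L'$. Evaluating it at a test point where it does not vanish gives
\begin{equation}\label{eq:all}
\log\|s\|\ge-O(\nu\Lambda M^9).
\end{equation}

\emph{Step 2: many sections have small index at $z$.} Let $u_i$ be the local parameters of Lemma~\ref{lem:disc}. Give the monomial $u^a=\prod u_i^{a_i}$ the weight $\sum a_i/\lambda_i$. The \emph{index} of a section is the least weight in its Taylor expansion at $z$. Put $\eta=M^{-11}$, and let $\Sigma\subseteq H^0(V,\nu L')$ be the subspace of sections of index greater than $\eta\nu$.

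By hypothesis, $\nu L$ has a section $s_0$ with $s_0(z)\ne0$. A monomial of weight at most $\eta\nu$ is a section of $\nu A_\lambda/\psi$. The corresponding sections $s_0u^a$ are linearly independent modulo $\Sigma$. Since $\prod_{i\le n}\lambda_i=1$, we get
\begin{equation}\label{eq:codim}
\operatorname{codim}\Sigma\ge(\eta\nu)^n/n!.
\end{equation}

\emph{Step 3: local generators.} Consider the polydisc $|u_i|_v<r_{i,v}$ given by Lemma~\ref{lem:disc}. We claim that on each smaller polydisc $\nu L'$ has a generator $\mathbf b$ such that $\log\|\mathbf b\|_v$ is constant if $v$ is finite, and varies by $O(\nu(\Lambda+M^{18}))$ if $v$ is archimedean.

For $\bar A$, use the section $1$, of norm $\max(1,|j|_v)^{-1}$. On a disc of radius less than $1$, this norm is constant for finite $v$ and varies by a bounded factor otherwise.

For $\bar B_t$, work on a product of two discs, each mapping to $Y$. If $n=1$, take the same disc twice with its two maps to $Y$, and restrict to the diagonal afterwards.

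For finite $v$, line bundles on closed polydiscs are trivial. The logarithm of the norm of a generator is harmonic in each variable, because $\bar B_t$ has curvature zero on the fibres. Harmonic functions on an open Berkovich disc are constant~\cite[Chapter~7]{BR}. This proves the claim for finite $v$.

For archimedean $v$, let $\omega_f$ be the differential attached to $f$, scaled to $L^2$-norm $1$. Let $\phi_{f,1},\phi_{f,2}$ be the primitives of its pullbacks to the two discs that vanish at the centres. The curvature of $\bar B_t$ is an absolute constant times
\[
dd^c\operatorname{Re}\sum_f t_f\,\phi_{f,1}\overline{\phi_{f,2}} .
\]
So there is a generator whose logarithmic norm is an absolute constant times this real part. Put $e=1$ if $n=2$ and $e=e_\alpha$ if $n=1$. On the disc of twice the radius, the pullback of $\omega_f$ has squared $L^2$-norm at most $e$. Hence $\phi_{f,i}\ll\sqrt e$ on our disc. The sum is thus $O(ge)=O(M^{18})$, and the claim follows.

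\emph{Step 4: sections of small index are large.} Let $s\notin\Sigma$ be a lattice section. Choose a monomial $u^a$ of least weight in its expansion. Its coefficient is a non-zero element of the fibre of $\nu L'$ at $z$. This element is independent of the local generator and is rational over $K$.

Apply Cauchy's inequality at each place, using Step 3, and sum with the weights $n_v$. This gives
\[
-\nu h_{\bar L'}(z)\le\log\|s\|+\sum_ia_iR(z_i)+O(\nu(\Lambda+M^{18})).
\]
Here $\sum a_iR(z_i)\ll M^8\cH\sum a_i/\lambda_i\le\nu\cH M^{-3}$. By \eqref{eq:Lambda} and $\psi\le M^2$, we conclude that
\begin{equation}\label{eq:large}
\log\|s\|\ge\nu\cH/(2\psi).
\end{equation}

\emph{Step 5: an upper bound.} Choose $\Z$-linearly independent lattice sections $s_1,\dots,s_r$ realizing the successive minima. Minkowski's second theorem gives
\[
\chi(\nu\bar L')\le r\log2-\sum_i\log\|s_i\|.
\]
At least $[K:\Q]\operatorname{codim}\Sigma$ of the $s_i$ lie outside $\Sigma$. Use \eqref{eq:large} for these and \eqref{eq:all} for the others. With \eqref{eq:dim} and \eqref{eq:codim}, we obtain
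\[
\frac{\chi(\nu\bar L')}{[K:\Q]\,\nu^{n+1}}\le O(\Lambda M^{27})-\frac{\eta^n\cH}{2\,n!\,\psi}.
\]
Comparison with \eqref{eq:lower} yields $\cH\ll\Lambda M^{51}$. For large $M$ this contradicts \eqref{eq:Lambda}.
\end{proof}

\subsection{The height pairing of large points}

The following estimate places no condition on the degrees of the points or on the ratio of their heights.

\begin{theorem}\label{thm:pairing}
Let $x,y\in Y(\Qb)$ be exceptional, not necessarily distinct, with $H(x),H(y)\ge M^{60}$. Then
\[
\sum_{f\in\cF}\bigg(\frac{\psi\,\langle x_f,y_f\rangle}{2\sqrt{H(x)H(y)}}-\rho_f(x,y)\bigg)^2\ll1 .
\]
\end{theorem}

\begin{proof}
Let $t\in\T$ with $\|t\|\le1$. Such $t$ are dense in the unit ball of $\R^\cF$.

Suppose first that $(x,y)$ lies on no $Z_\alpha$ with $\det\alpha\le M^6$. Take $n=2$, $z=(x,y)$ and $\delta=10/\psi$. By \eqref{eq:lef}, $L$ satisfies the hypotheses of Lemma~\ref{lem:base}. So Proposition~\ref{prop:vojta} applies, and gives
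\[
-\sum_ft_f\langle x_f,y_f\rangle\le45\sqrt{H(x)H(y)}/\psi .
\]
Hence the vector $(\langle x_f,y_f\rangle)_f$ has norm at most $45\sqrt{H(x)H(y)}/\psi$. By \eqref{eq:decay}, also $\sum_f\rho_f(x,y)^2\ll g/M^2\ll1$. This settles the first case.

Otherwise $(x,y)=\iota(z)$ for some $z\in Y_\alpha$ with $\det\alpha\le M^6$. Take $n=1$ and
\[
\delta=\frac1\psi\Big(1-2\sum_ft_f\rho_f(x,y)\Big).
\]
Then $|\delta|\le(1+2\sqrt g)/\psi\le1$. By \eqref{eq:lef}, $\delta$ is rational and $\deg L=e_\alpha>0$. So the stable base locus is empty, and Proposition~\ref{prop:vojta} gives
\[
-\sum_ft_f\Big(\frac{\psi\langle x_f,y_f\rangle}{2H(x)}-\rho_f(x,y)\Big)\le3 .
\]
This is the assertion with $H(x)$ in place of $\sqrt{H(x)H(y)}$. The ratio of these two numbers is $1+O(1/M)$ by (E1). The vector $(\rho_f(x,y))_f$ has norm at most $\sqrt g\le M$, so the replacement costs $O(1)$.
\end{proof}

\section{Levels with a common divisor}\label{sec:divisor}

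Fix $d\ge1$ and a square-free integer $M$ whose prime factors all exceed $64d^2$. Put $k=M^{1/20}$. Call a pair $(N,P)$ \emph{admissible} if $P$ is an exceptional point of degree at most $d$ on $X_0(N)^*$ and
\begin{equation}\label{eq:adm}
M\mid N,\qquad N\ge M^{250},\qquad 2^{\omega(N)}d\le k .
\end{equation}

\begin{theorem}\label{thm:structure}
There is an absolute constant $M_0>64$ such that the following holds for $M\ge M_0$.
\begin{enumerate}
\item[(i)] Up to Galois conjugacy, all admissible pairs belong to one isogeny class.
\item[(ii)] There is a set of primes $S_M$, depending only on $M$ and $d$, with $2^{\#S_M}\le M$ and the following property. For every admissible pair $(N,P)$, all prime factors of $N$ exceeding $64d^2$ lie in $S_M$.
\end{enumerate}
\end{theorem}

For a finite set $U$ of exceptional points of $Y^*$, let $\theta(U)$ be the least eigenvalue occurring among the matrices $(\rho_f(x,y))_{x,y\in U}$, $f\in\cF$. We use the same notation for the local kernels $\rho_{f,\ell}$ and their partial products. The following properties are immediate from Section~\ref{ssec:trees}.
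\begin{itemize}
\item $\theta$ is Galois-invariant, and does not decrease on passing to a subset.
\item For a union of sets in distinct isogeny classes, $\theta$ is the minimum of the individual values.
\item For a product set whose factors have positive $\theta$, it is at least the product of their values.
\end{itemize}

\begin{lemma}\label{lem:two}
Let $M$ be large. Let $x,x'\in Y^*$ be exceptional of degree at most $k$, and let $U$ be the union of their Galois orbits. Suppose that $\theta(U)\ge k^{-3}$ and that all lifts of $x,x'$ to $Y$ have $H\ge M^{60}$. Then $x$ and $x'$ are Galois conjugate.
\end{lemma}

\begin{proof}
Choose a lift of each $y\in U$. Sum Theorem~\ref{thm:pairing} over the at most $4k^2$ pairs in $U$. By Lemma~\ref{lem:rankone}, $\#\cF_1\ge k^{10}$. So for some $f\in\cF_1$, the Gram matrix of the vectors $\sqrt{\psi/(2H(y))}\,y_f$ differs from $(\rho_f(y,y'))$ by $O(k^{-4})$ in Hilbert--Schmidt norm. It is therefore positive definite, and the $y_f$ with $y\in U$ are linearly independent.

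The sum of the $y_f$ over a Galois orbit lies in the $f$-isotypic part of $J(\Q)\otimes\R$. Two disjoint orbits would give two independent vectors there, contrary to Theorem~\ref{thm:GZK}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Let $(N,P)$ be admissible. Let $(E,C)\in X_0(N)$ be a lift of $P$, and $\cI$ the isogeny class of $E$. Let $G_0\subseteq G_P\subseteq G$ be the stabilizers of $(E,C)$, $P$ and $\cI$ in $\Gal(\Qb/\Q)$. The first has index at most $k$, and the second has index at most $d$.

\emph{Step 1: heights are large.} Suppose that $E'\in\cI$ has $[\Q(j_{E'}):\Q]\le M$ and $h(j_{E'})<M^{60}$. Apply (E3) over a field of degree at most $M^2$. It links $E'$ to both $E$ and $E/C$ by isogenies of degree $O(M^{124})$. Every isogeny $E\to E/C$ has degree at least $N$, so $N\ll M^{248}$. This contradicts \eqref{eq:adm}. Since $2^{\omega(M)}k\le M$, every point of $Y^*$ of degree at most $k$ belonging to $\cI$ satisfies the height condition of Lemma~\ref{lem:two}.

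\emph{Step 2: a central cube.} The group $G$ acts on each tree $\cT_\ell$. The pair $(E,C)$ determines a path $\gamma_\ell\subset\cT_\ell$ of length $v_\ell(N)$. The group $G_0$ fixes this path pointwise, and $G_P$ preserves it up to reversal. So every vertex and every edge of $\gamma_\ell$ has a $G$-orbit of size at most $2d$.

A finite orbit in a tree has a centre, so $G$ stabilizes a vertex or an edge of $\cT_\ell$. Let $S$ be the set of primes $\ell\nmid M$ for which $G$ fixes no vertex. It is finite, because $G$ fixes the vertex of $E$ for almost all $\ell$. It depends only on $M$ and on the conjugacy class of $\cI$.

For $\ell\in S$, let $\cC_\ell$ consist of the two ends of the stable edge. For the other $\ell\nmid M$, let $\cC_\ell$ consist of one fixed vertex, chosen to be that of $E$ whenever possible. Then $G$ acts by translations on
\[
\cC=\prod_{\ell\nmid M}\cC_\ell\cong\mathbb F_2^S .
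\]
The group $G_0$ fixes a vertex of each tree, so it inverts no edge and acts trivially on $\cC$.

For $\ell\mid M$, choose an edge $\mathbf e_\ell$ of $\gamma_\ell$. For every $c\in\cC$ we obtain a point $(\mathbf e,c)\in Y^*$. It is fixed by $G_0$, so it has degree at most $k$.

\emph{Step 3: least eigenvalues.} Let $\ell\mid M$. By \eqref{eq:bad}, the off-diagonal entries in a row of the matrix of $\rho_{f,\ell}$ on $G\mathbf e_\ell$ have absolute sum at most $2d/\ell\le1/2$. Hence
\begin{equation}\label{eq:edges}
\theta\Big(\prod_{\ell\mid M}G\mathbf e_\ell\Big)\ge2^{-\omega(M)}\ge1/k .
\end{equation}

Next let $U\subseteq\cC$ be a union of at most two $G$-orbits. It is an affine subspace over $\mathbb F_2$, of size $2^a\le2k$. Choose a set $I\subseteq S$ of $a$ coordinates onto which $U$ projects bijectively. The matrix on $U$ is the entrywise product of two matrices. One is the tensor product of the $2\times2$ matrices on $\cC_\ell$, $\ell\in I$. The other comes from the remaining coordinates, and is positive semidefinite with unit diagonal. By the Schur product theorem and \eqref{eq:good},
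\begin{equation}\label{eq:cube}
\theta(U)\ge\prod_{\ell\in I}\Big(1-\frac{2\sqrt\ell}{\ell+1}\Big)\gg2^{-a}\gg1/k,
\end{equation}
since the factors with $\ell\ge17$ exceed $1/2$.

For any $c,c'\in\cC$, the union of the Galois orbits of $(\mathbf e,c)$ and $(\mathbf e,c')$ meets each isogeny class in a conjugate of $G(\mathbf e,c)\cup G(\mathbf e,c')$, or not at all. By \eqref{eq:edges} and \eqref{eq:cube}, it has $\theta\gg k^{-2}$. For large $M$ this exceeds $k^{-3}$.

\emph{Step 4: three applications of Lemma~\ref{lem:two}.} First, take two admissible pairs and form a point $(\mathbf e,c)$ for each. If the two isogeny classes were not conjugate, the union of the Galois orbits of these points would have $\theta\gg k^{-2}$. The lemma would make the points conjugate, which is absurd. This proves (i).

Second, the lemma shows that all the points $(\mathbf e,c)$, $c\in\cC$, are conjugate. An automorphism carrying one of them to another lies in $G$. So $G$ is transitive on $\cC$, and $2^{\#S}\le k$. Let $S_M$ consist of $S$ and the primes dividing $M$. Then $2^{\#S_M}\le k^2\le M$. By (i), $S_M$ is the same for all admissible pairs.

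Third, suppose that $\ell\mid N$, $\ell>64d^2$ and $\ell\notin S_M$. Take $c\in\cC$. Its coordinate $c_\ell$ is fixed by $G$. Choose a vertex $b\ne c_\ell$ of $\gamma_\ell$, and let $c'$ be obtained from $c$ by replacing $c_\ell$ with $b$. The point $(\mathbf e,c')$ is fixed by $G_0$ and is not conjugate to $(\mathbf e,c)$.

The set $\{c_\ell\}\cup Gb$ has at most $2d+1$ elements. By \eqref{eq:good}, the off-diagonal entries of $\rho_{f,\ell}$ on it have absolute value at most $2/\sqrt\ell<1/(4d)$. So this set has $\theta\ge1/2$. Combining this with \eqref{eq:edges}, and with \eqref{eq:cube} for $U=Gc$, the union of the Galois orbits of $(\mathbf e,c)$ and $(\mathbf e,c')$ again has $\theta\gg k^{-2}$. This contradicts the lemma and proves (ii).
\end{proof}

\section{Counting the levels}\label{sec:count}

For a finite set $S$ of primes and $\sigma>0$, the number of integers up to $X$ composed of primes in $S$ is at most
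\begin{equation}\label{eq:rankin}
X^\sigma\prod_{\ell\in S}(1-\ell^{-\sigma})^{-1}\ll_\sigma2^{\#S}X^\sigma .
\end{equation}

\subsection{All levels}

\begin{proof}[Proof of part \textup{(a)} of the Main Theorem]
Put
\[
z=X^{1/500},\qquad y_r=M_0(2^rd)^{20},\qquad y=M_0(d\log^2X)^{20}.
\]
If $y>z$, then $\log X\ll\log2d$ and the bound is trivial. So assume $y\le z$.

Let $s(N)$ be the largest divisor of $N$ composed of primes $\le y$. We have the elementary estimates
\[
\sum_{N\le X}2^{\omega(N)}\ll X\log X,\qquad \sum_{N\le X}\log^2s(N)\ll X\log^2y\ll X\log(2d)\log X .
\]
So we may discard all $N$ with $2^{\omega(N)}>\log^2X$ or $s(N)>\sqrt X$. We also discard $N\le\sqrt X$. Let $N\in\cE_d$ be one of the remaining levels, and put $r=\omega(N)$. Then $y_r\le y$.

\emph{Case 1: $N$ has a prime factor $p\in[y_r,z]$.} Then \eqref{eq:adm} holds with $M=p$. By Theorem~\ref{thm:structure}, $N/s(N)$ is composed of primes in $S_p$. By \eqref{eq:rankin} with $\sigma=1/10$, the number of such $N$ is
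\[
\ll\sum_{p\le z}\sqrt X\cdot pX^{1/10}\ll X^{2/3}.
\]

\emph{Case 2: $N$ has no such prime factor.} Then $N=sn$, where $s\le\sqrt X$ is composed of primes below $y_r$ and $n$ of primes above $z$. As $\omega(n)\le500$, all primes dividing $s$ are below $y_{\omega(s)+500}$. For a given $s$, the upper bound sieve leaves $O(X/(s\log X))$ values of $n$. It remains to show that $\sum1/s\ll\log2d$.

The $s$ with $\omega(s)\le\log2d$ are composed of primes below $(2d)^{O(1)}$. They contribute $O(\log2d)$ by Mertens' theorem. For $i>\log2d$ we have $\log y_{i+500}\ll i$. So the $s$ with $\omega(s)=i$ contribute at most
\[
\frac1{i!}\Big(\sum_{\ell<y_{i+500}}\frac1{\ell-1}\Big)^i\le\frac{(\log i+O(1))^i}{i!}.
\]
The sum of these terms over $i$ is bounded.
\end{proof}

\subsection{Levels with many prime factors}

\begin{proof}[Proof of part \textup{(b)}]
Fix an integer $q\ge\max(250,3/\eps)$. Let $N\in\cE_d$ with $N\le X$, and suppose that $r=\omega(N)$ is large in terms of $d$ and $q$. At least $r/2$ prime factors of $N$ exceed $64d^2$. Let $M$ be the product of the $\lfloor r/(2q)\rfloor$ smallest of them. Then $M^q\le N$, and for large $r$,
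\[
M\ge\lfloor r/(2q)\rfloor!\ge M_0(2^rd)^{20}.
\]
So Theorem~\ref{thm:structure} applies. It shows that $N$ is composed of primes in $S_M$ and primes up to $64d^2$. By \eqref{eq:rankin} with $\sigma=1/q$, each $M$ accounts for $O_{d,q}(MX^{1/q})$ levels. Summing over $M\le X^{1/q}$ gives $O_{d,q}(X^{3/q})$.
\end{proof}

\subsection{Square-free levels}

\begin{proof}[Proof of part \textup{(c)}]
For square-free $N$, the curve $X_0(N)^*$ has a single cusp. By (a), it suffices to count the levels with a CM point $P$ of degree at most $d$.

Let $(E,C)$ be any lift of $P$. Let $\cO=\End(E)$ have discriminant $D$ and fraction field $F$. The lift is defined over a multiquadratic extension of $\Q(P)$. Hence $\Pic(\cO)\cong\Gal(F(j_E)/F)$ has a subgroup of exponent at most $2$ and index at most $d$. Genus theory gives $\#\Pic(\cO)\ll_\eps d|D|^\eps$. By Siegel's theorem, $D$ lies in a finite set depending only on $d$.

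Suppose that a prime $\ell\mid N$ is inert in $F$ and does not divide $D$. Then the lift $w_\ell(E,C)$ has discriminant $\ell^2D$, which lies in the same finite set. So for one of finitely many fields $F$, all inert prime factors of $N$ are bounded in terms of $d$. The upper bound sieve leaves $O_d(X/\sqrt{\log X})$ such $N\le X$.

Conversely, let $N$ be a product of distinct primes congruent to $1$ modulo $4$. By Landau's method there are $\gg X/\sqrt{\log X}$ such $N\le X$. Let $E=\C/\Z[i]$, and consider the points $(E,E[\mathfrak n])$, where $\mathfrak n$ runs over the ideals of norm $N$. They form a single $W(N)$-orbit, and this orbit is Galois-stable. Its image is a non-cuspidal rational point of $X_0(N)^*$.
\end{proof}

\begin{thebibliography}{ACKP}

\bibitem[Abr]{Abr} D.~Abramovich, \emph{A linear lower bound on the gonality of modular curves}, Internat. Math. Res. Notices (1996), no.~20.

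\bibitem[ACKP]{ACKP} N.~Ad\v{z}aga, S.~Chidambaram, T.~Keller and O.~Padurariu, \emph{Rational points on hyperelliptic Atkin-Lehner quotients of modular curves and their coverings}, Res. Number Theory \textbf{8} (2022); arXiv:2203.05541.

\bibitem[ADK]{ADK} N.~Ad\v{z}aga, M.~Derickx and T.~Keller, \emph{Semi-stable models, local heights and quadratic Chabauty for $X_0(N)^*$}, arXiv:2609.40207.

\bibitem[AHS]{AHS} E.~Assaf, S.~Hashimoto and A.~Shnidman, \emph{Exceptional points on Atkin--Lehner quotients}, arXiv:2609.00516.

\bibitem[BR]{BR} M.~Baker and R.~Rumely, \emph{Potential theory and dynamics on the Berkovich projective line}, Amer. Math. Soc., 2010.

\bibitem[BPR]{BPR} Yu.~Bilu, P.~Parent and M.~Rebolledo, \emph{Rational points on $X_0^+(p^r)$}, Ann. Inst. Fourier \textbf{63} (2013).

\bibitem[Coh]{Coh} P.~Cohen, \emph{On the coefficients of the transformation polynomials for the elliptic modular function}, Math. Proc. Cambridge Philos. Soc. \textbf{95} (1984).

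\bibitem[DLF]{DLF} N.~Dogra and S.~Le Fourn, \emph{Quadratic Chabauty for modular curves and modular forms of rank one}, Math. Ann. \textbf{380} (2021).

\bibitem[Duk]{Duk} W.~Duke, \emph{The critical order of vanishing of automorphic $L$-functions with large level}, Invent. Math. \textbf{119} (1995).

\bibitem[Elk]{Elk} N.~Elkies, \emph{On elliptic $K$-curves}, in: Modular curves and abelian varieties, Progr. Math. \textbf{224}, Birkh\"auser, 2004.

\bibitem[Fre]{Fre} G.~Frey, \emph{Curves with infinitely many points of fixed degree}, Israel J. Math. \textbf{85} (1994).

\bibitem[GR]{GR} \'E.~Gaudron and G.~R\'emond, \emph{Th\'eor\`eme des p\'eriodes et degr\'es minimaux d'isog\'enies}, Comment. Math. Helv. \textbf{89} (2014).

\bibitem[GZ]{GZ} B.~Gross and D.~Zagier, \emph{Heegner points and derivatives of $L$-series}, Invent. Math. \textbf{84} (1986).

\bibitem[HKL]{HKL} S.~Hashimoto, T.~Keller and S.~Le Fourn, \emph{Rational points on $X_0(N)^*$ when $N$ is non-squarefree}, arXiv:2505.00680.

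\bibitem[KeMo]{KeMo} M.~Kenku and F.~Momose, \emph{Automorphism groups of the modular curves $X_0(N)$}, Compositio Math. \textbf{65} (1988).

\bibitem[KL]{KL} V.~Kolyvagin and D.~Logach\"ev, \emph{Finiteness of the Shafarevich--Tate group and the group of rational points for some modular abelian varieties}, Leningrad Math. J. \textbf{1} (1990).

\bibitem[KM]{KM} E.~Kowalski and P.~Michel, \emph{A lower bound for the rank of $J_0(q)$}, Acta Arith. \textbf{94} (2000).

\bibitem[Laz]{Laz} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, 2004.

\bibitem[Par]{Par} P.~Parent, \emph{Heights on squares of modular curves}, Algebra Number Theory \textbf{12} (2018).

\bibitem[Paz]{Paz} F.~Pazuki, \emph{Modular invariants and isogenies}, Int. J. Number Theory \textbf{15} (2019).

\bibitem[Rib]{Rib} K.~Ribet, \emph{Endomorphisms of semi-stable abelian varieties over number fields}, Ann. of Math. \textbf{101} (1975).

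\bibitem[SZ]{SZ} N.-P.~Skoruppa and D.~Zagier, \emph{Jacobi forms and a certain space of modular forms}, Invent. Math. \textbf{94} (1988).

\bibitem[Tur]{Tur} G.~C.~Turcas, \emph{On Serre's uniformity question and the Bombieri--Lang conjecture}, arXiv:2612.13015.

\bibitem[Voj]{Voj} P.~Vojta, \emph{Siegel's theorem in the compact case}, Ann. of Math. \textbf{133} (1991).

\bibitem[Yam]{Yam} M.~Yamauchi, \emph{On the traces of Hecke operators for a normalizer of $\Gamma_0(N)$}, J. Math. Kyoto Univ. \textbf{13} (1973).

\bibitem[Yu1]{Yu1} X.~Yuan, \emph{Big line bundles over arithmetic varieties}, Invent. Math. \textbf{173} (2008).

\bibitem[Yu2]{Yu2} X.~Yuan, \emph{On Vojta's proof of the Mordell conjecture}, preprint, 2025.

\bibitem[Zha]{Zha} S.~Zhang, \emph{Small points and adelic metrics}, J. Algebraic Geom. \textbf{4} (1995).

\end{thebibliography}

\end{document}
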